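\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\E}{\mathbb{E}}

\begin{document}

\title[A Sato--Tate law in residue classes]{A Sato--Tate law for Kloosterman sums in residue classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a horizontal Sato--Tate law for the Kloosterman sums $S(m,n,c)$, where $m,n$ are fixed and $c$ runs through all products of five primes from suitable dyadic intervals. The five local angles are asymptotically independent of each other and of any periodic weight whose period is at most a small power of $c$. In particular, in every fixed primitive residue class these sums are positive for half of the moduli and come arbitrarily close to Weil's bound.
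\end{abstract}

\maketitle

\section{Introduction}

Much is known about the Kloosterman sum $S(m,n,c)$ when $c$ is a fixed prime and $m$ or $n$ varies, and rather little when $m,n$ are fixed and the modulus varies. The main tool in the second, horizontal, aspect is the Kuznetsov formula. Blomer and Mili\'cevi\'c \cite{BM} showed that it yields power cancellation in smooth sums of the shape
\begin{equation}\label{first}
  \sum_{(c,q)=1} \frac{S(m,n,c)}{c^{1/2}} f(c) f_\infty\Bigl(\frac cX\Bigr)
\end{equation}
for any arithmetic weight $f:(\Z/q\Z)^\ast\to\mathbb{C}$ of moderate period, and hence in primitive residue classes. This is a statement about a first moment. No spectral formula is available for the higher moments, so it does not tell us how the values are distributed.

Katz \cite[Conjecture 1.2.5]{Ka80} conjectured that $S(m,n,p)/p^{1/2}$ follows the semicircle law as $p$ runs through the primes. For moduli with $k$ prime factors one expects the law of a product of $k$ independent semicircular variables \cite[Conjecture 12.12]{FKMS}. The difficulty is the independence. The sum splits into $k$ local factors, each of which depends on all $k$ primes. In order to use algebraic geometry at some of the primes one averages over another one, and the local factor at that prime is then out of control. In this article we show that the difficulty can be overcome for $k=5$, provided that the sizes of the primes are suitably chosen.

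Our setting is as follows. We write $x\sim X$ for $X<x\leq 2X$. Let $L$ be large, and let
\begin{equation}\label{ranges}
  \log L\leq T_1,\qquad 2T_1\leq T_2\leq \exp\bigl((\log L)^{1/10}\bigr),\qquad L^{3/5}\leq P\leq L^{5/8}.
\end{equation}
Let $\cC$ be the set of \emph{all} products $c=p_1\cdots p_5$ of primes with
\[ p_1\sim T_1,\qquad p_2\sim T_2,\qquad p_3\sim P,\qquad L<p_4<p_5\leq 2L. \]
For $c\in\cC$ coprime to $mn$, Weil's bound allows us to define angles $\theta_i(c)\in[0,\pi]$ by
\[ S\bigl(m\,\overline{c/p_i},\,n\,\overline{c/p_i},\,p_i\bigr)=2p_i^{1/2}\cos\theta_i(c), \]
and twisted multiplicativity gives
\begin{equation}\label{twisted}
  \frac{S(m,n,c)}{c^{1/2}}=\prod_{i=1}^5 2\cos\theta_i(c).
\end{equation}
The functions $U_j(\theta)=\sin((j+1)\theta)/\sin\theta$, $j\geq0$, are orthonormal for the Sato--Tate measure $\mu_{\mathrm{ST}}=\frac2\pi\sin^2\theta\,d\theta$. The main result bounds all of the corresponding Weyl sums.

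\begin{theorem}\label{main}
Assume \eqref{ranges}. Let $m,n$ be non-zero integers, let $1\leq q\leq L^{1/40}$, and let $f:(\Z/q\Z)^\ast\to\mathbb{C}$. Then for any integers $j_1,\dots,j_5\geq0$, not all zero, one has
\[
  \sum_{\substack{c\in\cC\\ (c,mnq)=1}} f(c)\prod_{i=1}^5 U_{j_i}(\theta_i(c))
  \ll \|f\|_\infty\frac{|\cC|}{(\log L)^{1/100}}\prod_{i=1}^5(j_i+1).
\]
The implied constant is absolute.
\end{theorem}

There is no average over $m$ or $n$, and no restriction on their size. The choice $j_1=\dots=j_5=1$ gives the analogue of \eqref{first} for the set $\cC$.

Take $f$ to be the indicator function of a primitive class modulo $q\leq(\log L)^{1/101}$. By the Siegel--Walfisz theorem in the variable $p_3$, this class contains $(1+o(1))|\cC|/\phi(q)$ elements of $\cC$. If $m,n$ are fixed and $L$ is large, they are all coprime to $mn$. Weyl's criterion therefore gives the following.

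\begin{cor}\label{cor1}
Fix non-zero integers $m,n$. Let $L\to\infty$, subject to \eqref{ranges}, $q\leq(\log L)^{1/101}$ and $(a,q)=1$. Then the points
\[ (\theta_1(c),\dots,\theta_5(c)),\qquad c\in\cC,\quad c\equiv a\pmod q, \]
become equidistributed in $[0,\pi]^5$ with respect to $\mu_{\mathrm{ST}}^{\otimes5}$.
\end{cor}

Inserting this into \eqref{twisted}, we find the limiting distribution of the sums themselves.

\begin{cor}\label{cor2}
In the situation of Corollary~\ref{cor1}, the numbers $S(m,n,c)/c^{1/2}$ converge in distribution to a product of five independent semicircular variables on $[-2,2]$. In particular, each sign occurs for a proportion $1/2+o(1)$ of the moduli, and every non-empty open subinterval of $[-32,32]$ contains a positive proportion of the values.
\end{cor}

The study of signs at almost prime moduli began with Fouvry and Michel \cite{FM}, who combined the Kuznetsov formula, the vertical Sato--Tate law and a sieve to find both signs among moduli with at most $23$ prime factors. After many improvements this number now stands at $3$, by work of Matom\"aki and Xi \cite{MX}, of Hu, Liu and Zhang, and of Liu; see \cite[Section 1]{MX} for the history. This approach does not produce a limiting distribution. As explained in \cite[Section 2.1]{MX}, one knows the laws of two complementary groups of local factors but not their joint law, and one has to resort to a rearrangement inequality.

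Closest to our work is the recent paper of Li and Zhong \cite{LZ}. They construct weights on products of three primes with respect to which each sign of $S(1,1,c)$ has proportion $1/2$. These weights are supported on special moduli, arising from configurations in which many linear forms are simultaneously prime. Theorem~\ref{main} needs two more prime factors. In return it counts every modulus in a box with weight one, it determines the whole distribution, and it is quantitative and uniform in $m$, $n$ and $f$.

We describe the proof, writing $c=rp\ell\ell'$ with $r=p_1p_2$. The local factor at $\ell$ depends on $r$ and $\ell'$ only through $r\ell'\bmod\ell$. As $r$ runs through a set $\cR$ of divisors of a number $Q$, the local factors at $\ell$ and $\ell'$ therefore become functions on the vertices of a graph, in which two fractions are joined when their determinant is $Q/r$. This grouping by determinants also underlies \cite{LZ}. The factor at $p$ lives on the edges, and we bound the resulting matrix by the trace method. Such graphs with small prime labels are in the spirit of \cite{HR} and \cite{OAI}, and we count walks by an argument of Bandeira and van Handel \cite{BvH}.

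Two further ingredients are needed. First, $Q$ can be at most a small power of $L$, so that $|\cR|=o((\log L)^2)$. Square-root cancellation in $r$ then does not compensate for the sparsity of the primes $\ell,\ell'$, and the primality conditions must be kept inside the trace. We achieve this by a large sieve in $p$. The outcome, Theorem~\ref{general} in Section~\ref{TraceSection}, allows a completely arbitrary weight in $(r,\ell,\ell')$. Secondly, if $j_3=0$, the factor at $p$ does not oscillate. In Section~\ref{HolderSection} we treat this case by H\"older's inequality with an exponent of size $\log L/\log\log L$. This turns the few dilations $r$ into so many almost orthogonal functions that an elementary spacing argument suffices.

We stress that the result falls short of the conjectures quoted above. It says nothing about prime moduli. The moduli in $\cC$ are not typical products of five primes, and the proof depends on having two very small primes and two large primes of the same size. The saving is a power of a logarithm, not a power of $c$ as in \cite{BM}.

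Throughout, $L$ is sufficiently large, all implied constants are absolute, and $C$ is an absolute constant whose value may vary.

\section{Encoding of the local angles}\label{EncodingSection}

For a prime $p$ and $j\geq0$ we define a real function on $\F_p$ by
\[ K_{j,p}(x)=\frac{U_j(\theta)}{j+1},\qquad\text{where}\quad S(m\bar x,n\bar x,p)=2p^{1/2}\cos\theta, \]
if $p\nmid mnx$, and by $K_{j,p}(x)=0$ otherwise. Then $|K_{j,p}|\leq1$. We assume that $\|f\|_\infty\leq1$, and we extend $f$ by zero to the non-primitive classes. Let $\cP$ be the set of primes $p\sim P$, and let $\cL$ be the set of primes $\ell\sim L$.

Put $J=\lfloor(\log L)^{7/8}\rfloor$. By \eqref{ranges} there are at least $J$ primes in each of the intervals $(T_i,2T_i]$, so we can partition these primes into blocks of between $J$ and $2J$ elements. Fix one block in each of the two intervals. Let $\cR$ be the set of products $p_1p_2$ with one prime from each block, and let $Q$ be the product of all primes in the two blocks. Then
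\begin{equation}\label{RQ}
  |\cR|\asymp(\log L)^{7/4},\qquad \log\log L\leq \log Q\ll(\log L)^{39/40}.
\end{equation}
We combine the arithmetic weight and the two small local factors into the function
\[ H(r,z)=f(rz)K_{j_1,p_1}(p_2z)K_{j_2,p_2}(p_1z),\qquad r=p_1p_2\in\cR. \]
It is bounded by $1$ and has period $qQ$ in $z$. After division by $\prod_i(j_i+1)$, the contribution of our pair of blocks to the sum in Theorem~\ref{main} is
\begin{equation}\label{Sigma}
  \Sigma=\sum_{p\in\cP}\sum_{r\in\cR}\sum_{\substack{\ell,\ell'\in\cL\\ \ell<\ell'}}
  H(r,p\ell\ell')K_{j_3,p}(r\ell\ell')K_{j_4,\ell}(rp\ell')K_{j_5,\ell'}(rp\ell).
\end{equation}
Put $M=|\cR||\cP||\cL|^2$. The sum of $M$ over all pairs of blocks is $\ll|\cC|$, so Theorem~\ref{main} is a consequence of the three bounds
\begin{equation}\label{claim}
  \frac{\Sigma}{M}\ll\begin{cases}
  (\log L)^{-1/6}, & j_3\geq1,\\
  (\log L)^{-1/100}, & j_3=0,\ j_4+j_5\geq1,\\
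  (\log L)^{-1/4}, & j_3=j_4=j_5=0,\ j_1+j_2\geq1.
  \end{cases}
\end{equation}
The first is proved in Section~\ref{TraceSection} and the other two in Section~\ref{HolderSection}.

\section{Sums of products of Kloosterman sums}\label{ProductSection}

This section contains the input from algebraic geometry. The first lemma is an instance of the principle developed in \cite{FKM}. We need it with an explicit dependence on the number of factors, and we give the proof in Section~\ref{SheafSection}.

\begin{lemma}\label{products}
Let $p$ be an odd prime and $j\geq1$. Let $g_1,\dots,g_h\in\F_p[x]$ be separable polynomials of degree $1$ or $2$ such that $g_1\neq\pm g_i$ for all $i\geq2$. Then, for every $b\in\F_p$,
\[ \Bigl|\sum_{x\in\F_p}e\Bigl(\frac{bx}{p}\Bigr)\prod_{i=1}^hK_{j,p}(g_i(x))\Bigr|\leq4hp^{1/2}. \]
\end{lemma}

From this we derive a large sieve inequality in $p$.

\begin{lemma}\label{sieve}
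Let $j\geq1$ and $L^{3/5}\leq P\leq L^{5/8}$. For $1\leq i\leq h$ let $r_i\leq P$ be a positive integer, and let $v_i,v_i'\in\Z^2$ be linearly independent, with coordinates at most $P^{1/2}/2$ in absolute value. Suppose that $\{\mathbb{Q}v_1,\mathbb{Q}v_1'\}\neq\{\mathbb{Q}v_i,\mathbb{Q}v_i'\}$ for all $i\geq2$. Then, for any complex numbers $|\beta_\lambda|\leq1$,
\[
  \sum_{p\in\cP}\Bigl|\sum_{\lambda\in[1,2L]^2\cap\Z^2}\beta_\lambda\prod_{i=1}^hK_{j,p}\bigl(r_i(\lambda\cdot v_i)(\lambda\cdot v_i')\bigr)\Bigr|\ll h|\cP|L^{11/6}.
\]
\end{lemma}

\begin{proof}
Denote the product by $\Pi_p(\lambda)$. We remove the absolute values by inserting coefficients of modulus one, and apply the Cauchy--Schwarz inequality in $\lambda$. This bounds the square of the left-hand side by
\[ 4L^2\sum_{p,p'\in\cP}\Bigl|\sum_\lambda\Pi_p(\lambda)\Pi_{p'}(\lambda)\Bigr|. \]

The determinant of any two of our vectors is at most $P/2$ in absolute value, so independent vectors remain independent modulo every $p\in\cP$. Hence, for $p\nmid\lambda_2$, the arguments of $K_{j,p}$ satisfy the hypotheses of Lemma~\ref{products} as polynomials in $\lambda_1$.

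Let $p\neq p'$ and $(\lambda_2,pp')=1$. By Lemma~\ref{products} and the Chinese remainder theorem, every additively twisted complete sum of $\Pi_p\Pi_{p'}$ over $\lambda_1\bmod pp'$ is $\ll h^2P$. Since $2L<pp'$, completion shows that the sum over $\lambda_1\leq2L$ is $\ll h^2P\log P$. The remaining $\lambda_2$ contribute $O(L^2/P)$ in total. Estimating the terms $p=p'$ trivially, we arrive at
\[ \ll L^2\Bigl(|\cP|L^2+|\cP|^2\bigl(h^2LP\log P+L^2/P\bigr)\Bigr)\ll h^2|\cP|^2L^{11/3}. \qedhere\]
\end{proof}

\section{Application of the trace method}\label{TraceSection}

In this section we prove a general inequality and deduce the first bound in \eqref{claim}. We begin with a count of walks, obtained by the comparison argument of \cite[Section 2]{BvH}.

\begin{lemma}\label{walks}
Let $D,k\geq1$. In a simple graph with all degrees at most $D$, there are at most $(C(D+k))^k$ closed walks of length $2k$ which start at a given vertex and traverse no edge exactly once.
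\end{lemma}

\begin{proof}
Such a walk visits $u\leq k+1$ vertices. Its pattern is the sequence obtained by numbering these vertices in order of first appearance. A given pattern belongs to at most $D^{u-1}$ of our walks. In the complete graph on $N=\lceil D\rceil+k$ vertices it belongs to $N(N-1)\cdots(N-u+1)\geq D^u$ walks.

Let $Y$ be a random symmetric $N\times N$ matrix with zero diagonal, whose entries above the diagonal are independent and equal $2$ or $-1$ with probabilities $1/3$ and $2/3$. These entries have mean zero, and all their higher moments are at least $1$. The number of our walks is therefore at most $D^{-1}\E\tr Y^{2k}\leq(k+2)\E\|Y\|^{2k}$. For $t>0$ one has $\|Y\|\leq C(N^{1/2}+t)$ with probability at least $1-4e^{-t^2}$ \cite[Corollary 4.4.8]{Ve}. Hence $\E\|Y\|^{2k}\leq(C(N+k))^k$.
\end{proof}

In the following theorem $Q$, $\cR$ and $\cL$ are not restricted to the choices made in Section~\ref{EncodingSection}.

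\begin{theorem}\label{general}
Let $j\geq1$ and $L^{3/5}\leq P\leq L^{5/8}$. Let $Q,q,k$ be positive integers and $\cR$ a non-empty set of positive divisors of $Q$ such that
\begin{equation}\label{small}
  Q^{19}q^2(2|\cR|)^{2k}\leq L^{1/7}.
\end{equation}
Let $\cL$ be a non-empty set of integers $\ell\sim L$ coprime to $Q$. Let $w(r,\ell,\ell')$ be a function bounded by $1$ and supported on triples in $\cR\times\cL^2$ with $(\ell,\ell')=1$. Let $D\geq1$, and suppose that for every $\ell$ and $x$ there are at most $D$ pairs $(r,\ell')$ with
\[ r\ell'\equiv x\pmod\ell,\qquad |w(r,\ell,\ell')|+|w(r,\ell',\ell)|\neq0. \]
For each $p\in\cP$ let $F_p(\ell,x)$, $G_p(\ell,x)$ and $H_p(r,z)$ be functions bounded by $1$, of period $\ell$ in $x$ and of period $qQ$ in $z$. Then
\begin{multline*}
  \sum_{p\in\cP}\Bigl|\sum_{r,\ell,\ell'}w(r,\ell,\ell')H_p(r,\ell\ell')K_{j,p}(r\ell\ell')F_p(\ell,r\ell')G_p(\ell',r\ell)\Bigr|\\
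  \ll(D+k)^{1/2}\Bigl(\frac{QL}{|\cL|}\Bigr)^{1/(2k)}|\cP||\cL|L.
\end{multline*}
\end{theorem}

\begin{proof}
Let $\cF$ be the set of all reduced fractions $a/\ell\in\mathbb{Q}$ with $\ell\sim L$. We draw an arc with label $r\in\cR$ from $a/\ell$ to $a'/\ell'$ if
\begin{equation}\label{arc}
  a\ell'-a'\ell=Q/r.
\end{equation}
Two vertices are joined by at most one arc. Along an arc we have
\begin{equation}\label{vertex}
  r\ell'\equiv Q\bar a\pmod\ell,\qquad r\ell\equiv-Q\,\overline{a'}\pmod{\ell'}.
\end{equation}
A residue class to a modulus exceeding $L$ has at most one element in $(L,2L]$. An arc is therefore determined by one endpoint, its direction and its label, and the underlying undirected graph has degrees at most $2|\cR|$.

Call an arc \emph{active} if $w(r,\ell,\ell')\neq0$. By \eqref{vertex}, every vertex meets at most $2D$ active arcs. Each triple in the support of $w$ comes from exactly one arc starting in $[0,1)$. Indeed, \eqref{arc} determines $a$ modulo $\ell$, and both fractions are reduced because $(\ell\ell',Q)=1$.

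Put $B=\lfloor L^2/Q\rfloor\geq L^2/(2Q)$. By \eqref{arc}, every arc moves to the left by less than $1/B$. For integers $0\leq b<B$ let
\[ I_b=\Bigl[\frac bB,\frac{b+1}B\Bigr),\qquad \cF_b=\cF\cap\Bigl[\frac{b-1}B,\frac{b+1}B\Bigr), \]
and let $V_b$ be the number of elements of $\cF_b$ with denominator in $\cL$. Distinct elements of $\cF$ are at least $1/(4L^2)$ apart, and so
\begin{equation}\label{Vb}
  V_b\leq|\cF_b|\leq17Q,\qquad\sum_bV_b\leq2\sum_{\ell\in\cL}\phi(\ell)\leq4L|\cL|.
\end{equation}
Let $A_{p,b}$ be the matrix indexed by $\cF_b$ whose entry at an arc \eqref{arc} starting in $I_b$ is
\[ w(r,\ell,\ell')H_p(r,\ell\ell')K_{j,p}(r\ell\ell'), \]
and whose other entries vanish. By \eqref{vertex}, the factor $F_p$ depends only on the starting point of the arc and $G_p$ only on its end point. The sum in the theorem is thus at most $\sum_{p,b}\|A_{p,b}\|V_b$. We shall show that
\begin{equation}\label{trace}
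  \sum_{p\in\cP}\sum_b\tr\bigl((A_{p,b}A_{p,b}^\ast)^k\bigr)\leq(C(D+k))^k|\cP|L^2.
\end{equation}
Together with \eqref{Vb} and H\"older's inequality, this gives
\[ \sum_{p,b}\|A_{p,b}\|V_b\ll\bigl(|\cP||\cL|L\bigr)^{1-1/(2k)}\bigl(Q|\cP|L^2\bigr)^{1/(2k)}(D+k)^{1/2}, \]
which is the assertion.

To prove \eqref{trace}, we expand each trace as a sum over closed walks of length $2k$ along active arcs, traversed alternately forwards and backwards. Every term has modulus at most $1$. By Lemma~\ref{walks}, the walks which traverse no edge exactly once contribute at most $17QB|\cP|(C(D+k))^k$, which is acceptable.

For the other walks we change coordinates. We may discard those $b$ for which $\cF\cap I_b$ is empty. For every other $b$ we choose $\alpha_1/\lambda_1\in\cF\cap I_b$ and integers $\alpha_2,\lambda_2$ with
\[ \alpha_1\lambda_2-\alpha_2\lambda_1=1,\qquad1\leq\lambda_2\leq\lambda_1. \]
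The vector $\lambda=(\lambda_1,\lambda_2)\in[1,2L]^2$ determines $\alpha_1\in[0,\lambda_1)$, so the map $b\mapsto\lambda$ is injective. Put $\alpha=(\alpha_1,\alpha_2)$. Every $a/\ell\in\cF_b$ satisfies $(a,\ell)=(\alpha\cdot v,\lambda\cdot v)$ for a unique primitive vector $v=(x,y)\in\Z^2$, and
\[ |y|=|\alpha_1\ell-a\lambda_1|\leq4L^2\cdot\frac2B\leq16Q,\qquad|x|=\frac{|\ell-\lambda_2y|}{\lambda_1}\leq18Q. \]
In this way $\cF_b$ is identified with the set $\cW_b$ of primitive vectors $v\in[-18Q,18Q]^2$ with
\[ L<\lambda\cdot v\leq2L,\qquad(b-1)\,\lambda\cdot v\leq B\,\alpha\cdot v<(b+1)\,\lambda\cdot v. \]
Distinct elements of $\cW_b$ are linearly independent. Equation \eqref{arc} becomes $\det(v,v')=Q/r$, so the arcs and their labels depend only on the set $\cW_b$. Half-planes cut out $O(N^2)$ different subsets from $N$ points in the plane. Since $\cW_b$ is cut out by four half-planes from $O(Q^2)$ points, only $O(Q^{16})$ different sets $\cW_b$ occur.

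Now fix one of these sets $\cW$, a residue class of $\lambda$ modulo $qQ$, and a closed walk $v_1,\dots,v_{2k},v_{2k+1}=v_1$ in $\cW$ which traverses some edge exactly once. Let $r_1,\dots,r_{2k}$ be its labels. By \eqref{small}, the number of ways to make these choices is
\[ \ll Q^{16}\cdot(qQ)^2\cdot Q(2|\cR|)^{2k}\leq L^{1/7}. \]
For those $b$ which have $\cW_b=\cW$ and $\lambda$ in the chosen class, the contribution of this walk to the trace has the form
\[ \gamma_p\,\beta_\lambda\prod_{i=1}^{2k}K_{j,p}\bigl(r_i(\lambda\cdot v_i)(\lambda\cdot v_{i+1})\bigr),\qquad|\gamma_p|,|\beta_\lambda|\leq1. \]
Here $\gamma_p$ collects the values of $H_p$. It is independent of $b$ because $\lambda$ is fixed modulo $qQ$. The factor $\beta_\lambda$ collects the values of $w$ and the conditions on the directions and starting points of the arcs. It is independent of $p$. We set $\beta_\lambda=0$ for all other $\lambda$.

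Since $18Q\leq P^{1/2}/2$ and $k\leq\log L$ by \eqref{small}, Lemma~\ref{sieve} bounds the sum over $p$ and $b$ by $O(|\cP|L^{11/6}\log L)$. All these walks together therefore contribute $\ll|\cP|L^{11/6+1/7}\log L\ll|\cP|L^2$. This proves \eqref{trace}.
\end{proof}

We return to the notation of Section~\ref{EncodingSection} and assume that $j_3\geq1$. For $\ell\in\cL$ and $x\in\F_\ell^\ast$, let $d(\ell,x)$ be the number of $(r,\ell')\in\cR\times\cL$ with $r\ell'\equiv x\pmod\ell$. The products $r\ell'$ are distinct and at most $2QL$. Separating the principal characters and applying the large sieve \cite[Theorem 7.13]{IK} to the others, we obtain
\begin{align*}
  \sum_{\ell\in\cL}\sum_{x\in\F_\ell^\ast}d(\ell,x)^2&=\sum_{\ell\in\cL}\frac1{\ell-1}\sum_{\chi\,(\ell)}\Bigl|\sum_{r,\ell'}\chi(r\ell')\Bigr|^2\\
  &\ll\frac{|\cR|^2|\cL|^3}{L}+\frac{(L^2+QL)|\cR||\cL|}{L}\ll|\cR||\cL|^2\log L,
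\end{align*}
where the last step uses \eqref{RQ}.

Put $D=(\log L)^{7/6}$, and let $w$ be the indicator function of the conditions
\[ \ell<\ell',\qquad d(\ell,r\ell')\leq D,\qquad d(\ell',r\ell)\leq D. \]
At most $2D^{-1}\sum d(\ell,x)^2$ triples with $\ell<\ell'$ violate one of the last two conditions. Inserting $w$ into \eqref{Sigma} therefore changes $\Sigma$ by $O(MD^{-1}\log L)$.

To the modified sum we apply Theorem~\ref{general} with $j=j_3$, $k=\lceil\log Q\rceil$ and
\[ F_p(\ell,x)=K_{j_4,\ell}(px),\qquad G_p(\ell,x)=K_{j_5,\ell}(px),\qquad H_p(r,z)=H(r,pz). \]
By \eqref{RQ}, the left-hand side of \eqref{small} is at most $L^{1/20+o(1)}$. Moreover $k\leq D$ and $(QL/|\cL|)^{1/(2k)}\ll1$. Hence
\[ \frac{\Sigma}{M}\ll\frac{\log L}{D}+\frac{D^{1/2}\log L}{|\cR|}\ll(\log L)^{-1/6}, \]
which is the first bound in \eqref{claim}.

\section{Application of H\"older's inequality}\label{HolderSection}

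Suppose that $j_3=0$ and $j_4+j_5\geq1$. The factor $K_{0,p}(r\ell\ell')$ does not depend on $r$, so that
\[ |\Sigma|\leq\sum_{p\in\cP}\sum_{\substack{\ell,\ell'\in\cL\\ \ell\neq\ell'}}\Bigl|\sum_{r\in\cR}H(r,p\ell\ell')K_{j_4,\ell}(rp\ell')K_{j_5,\ell'}(rp\ell)\Bigr|. \]
The right-hand side is symmetric in $j_4$ and $j_5$, and we may assume that $j_4\geq1$. Put
\[ s=\lceil\log L/\log\log L\rceil. \]
We apply H\"older's inequality with exponent $2s$. By positivity we may then replace $H(r,p\ell\ell')$ with $H(r,z)$ and sum over all $z$ modulo $qQ$. Expanding the power, and writing $\E$ for averages, we find that
\begin{equation}\label{holder}
  \Bigl(\frac{|\Sigma|}{M}\Bigr)^{2s}\leq\frac{qQ}{|\cP||\cL|^2}\E_{\mathbf r\in\cR^{2s}}|\mathcal T(\mathbf r)|,
\end{equation}
where
\[ \mathcal T(\mathbf r)=\sum_{p}\sum_{\ell\neq\ell'}\prod_{i=1}^{2s}K_{j_4,\ell}(r_ip\ell')K_{j_5,\ell'}(r_ip\ell). \]

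Let $\Xi$ be the set of pairs $\xi=(\ell,x)$ with $\ell\in\cL$ and $x\in\F_\ell^\ast$, so that $|\Xi|\leq4L^2$. For $\xi_1=(\ell_1,x_1)$ and $\xi_2=(\ell_2,x_2)$ put
\[ \rho(\xi_1,\xi_2)=\E_{r\in\cR}K_{j_4,\ell_1}(rx_1)K_{j_4,\ell_2}(rx_2), \]
and let $N(\xi_1,\xi_2)$ be the number of $(\ell',p,p')\in\cL\times\cP^2$ with
\begin{equation}\label{system}
  p\ell'\equiv x_1\ (\ell_1),\qquad p'\ell'\equiv x_2\ (\ell_2),\qquad p\ell_1\equiv p'\ell_2\ (\ell').
\end{equation}
The factors $K_{j_5,\ell'}$ in $\mathcal T(\mathbf r)$ depend only on $(\ell',p\ell\bmod\ell')\in\Xi$. We remove them by the Cauchy--Schwarz inequality in this pair, and then average over $\mathbf r$. This gives
\begin{equation}\label{cauchy}
  \E_{\mathbf r}|\mathcal T(\mathbf r)|^2\leq4L^2\sum_{\xi_1,\xi_2}N\rho^{2s}\leq4L^2\Bigl(\sum_{\xi_1,\xi_2}N^2\Bigr)^{1/2}\Bigl(\sum_{\xi_1,\xi_2}\rho^{4s}\Bigr)^{1/2}.
\end{equation}

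We first estimate $N$. In \eqref{system}, $\xi_1$ and $p$ determine $\ell'$, and $p'$ then determines $\xi_2$. Hence $\sum N\leq|\Xi||\cP|^2$. A solution with $p=p'$ has $\ell_1=\ell_2$, and so $\xi_1=\xi_2$. For a solution with $p\neq p'$ we use the reciprocity formula
\[ \frac{\overline{p\ell'}}{\ell_1}+\frac{\overline{p\ell_1}}{\ell'}+\frac{\overline{\ell_1\ell'}}{p}\equiv\frac1{p\ell_1\ell'}\pmod1 \]
and subtract its analogue for $p',\ell_2,\ell'$. The middle terms cancel by \eqref{system}. Thus $\bar x_1/\ell_1-\bar x_2/\ell_2$ lies within $1/(PL^2)$ of a fraction with exact denominator $pp'$. Distinct fractions with denominators at most $4P^2$ are at least $1/(16P^4)$ apart, and $32P^3<L^2$ by \eqref{ranges}. So $\xi_1$ and $\xi_2$ determine $pp'$, and there are at most two solutions with $p\neq p'$. We conclude that $N\leq2+|\cP|\mathbf 1_{\xi_1=\xi_2}$, and therefore
\begin{equation}\label{Nbound}
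  \sum_{\xi_1,\xi_2}N^2\ll L^2P^2.
\end{equation}

Next, we have
\[ \sum_{\xi_1,\xi_2}\rho^{4s}=\E_{\mathbf r\in\cR^{4s}}\Bigl(\sum_{\ell\in\cL}\sum_{x\in\F_\ell}\prod_{i=1}^{4s}K_{j_4,\ell}(r_ix)\Bigr)^2. \]
Since $2Q<L$, distinct elements of $\cR$ are incongruent modulo $\ell$, even up to sign. If some entry of $\mathbf r$ occurs exactly once, Lemma~\ref{products} shows that the square is $\ll s^2L^3$. All other $\mathbf r$ have at most $2s$ distinct entries. By \eqref{RQ}, their proportion is at most
\[ \binom{|\cR|}{2s}\Bigl(\frac{2s}{|\cR|}\Bigr)^{4s}\leq\Bigl(\frac{2es}{|\cR|}\Bigr)^{2s}\leq(\log L)^{-s}\leq\frac1L, \]
and for them we use the trivial bound $16L^4$. Hence
\begin{equation}\label{rhobound}
  \sum_{\xi_1,\xi_2}\rho^{4s}\ll s^2L^3.
\end{equation}

From \eqref{cauchy}--\eqref{rhobound} we obtain $\E|\mathcal T(\mathbf r)|\ll s^{1/2}L^{9/4}P^{1/2}$. Now \eqref{holder} yields
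\[ \Bigl(\frac{|\Sigma|}{M}\Bigr)^{2s}\leq qL^{1/4+o(1)}P^{-1/2}\leq L^{1/40-1/20+o(1)}\leq L^{-1/50}. \]
Thus $|\Sigma|/M\leq L^{-1/(100s)}\ll(\log L)^{-1/100}$, which is the second bound in \eqref{claim}.

Finally let $j_3=j_4=j_5=0$. We assume that $j_1\geq1$, the case $j_2\geq1$ being the same. Fix $p_1,p_2,p$. We may suppose that $p_1\nmid q$, since otherwise $H$ vanishes. The summand in \eqref{Sigma} is now symmetric in $\ell$ and $\ell'$. Up to $O(|\cL|)$ diagonal terms, it is therefore enough to bound
\begin{equation}\label{last}
  \sum_{\substack{\ell,\ell'\in\cL\\(\ell\ell',mn)=1}}H(p_1p_2,p\ell\ell').
\end{equation}

We split $\ell$ and $\ell'$ into primitive classes modulo $q'=qp_2$. On each pair of classes only the factor $K_{j_1,p_1}(p_2p\ell\ell')$ varies. Consider the matrix with entries $K_{j_1,p_1}(p_2pxy)$, where $x,y\in\F_{p_1}^\ast$. By Lemma~\ref{products}, two of its columns with $y\neq\pm y'$ have inner product $O(p_1^{1/2})$, so its norm is $\ll p_1^{3/4}$. By the Brun--Titchmarsh inequality, each class modulo $q'p_1$ contains $\ll|\cL|/(\phi(q')p_1)$ elements of $\cL$. Hence \eqref{last} is
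\[ \ll\phi(q')^2\cdot p_1^{3/4}\cdot p_1\Bigl(\frac{|\cL|}{\phi(q')p_1}\Bigr)^2=\frac{|\cL|^2}{p_1^{1/4}}\leq\frac{|\cL|^2}{(\log L)^{1/4}}. \]
This is the third bound in \eqref{claim}, and Theorem~\ref{main} follows.

\section{Proof of Lemma~\ref{products}}\label{SheafSection}

We may assume that $p\nmid mn$. Let $\psi(x)=e(x/p)$, and write $\mathcal A_\psi(g)$ for the Artin--Schreier sheaf attached to a rational function $g$. We use the following facts about the normalized Kloosterman sheaf $\mathcal K$ on $\mathbb G_m/\F_p$, see \cite[4.1.1, 10.4.5, 11.1]{Ka88}. It is lisse of rank $2$ and pure of weight $0$, with trivial determinant and trace function $-S(1,x,p)/p^{1/2}$. Its geometric monodromy group is $\mathrm{SL}_2$, and it is tame at $0$. After pullback by $u\mapsto u^2$, the wild inertia group at $\infty$ acts as on $\mathcal A_\psi(2u)\oplus\mathcal A_\psi(-2u)$.

For a separable polynomial $g$ of degree $1$ or $2$, let $\mathcal K_g$ be the pullback of $\mathcal K$ by $x\mapsto mn/g(x)^2$. It is lisse where $g\neq0$ and tame at $\infty$. Its geometric monodromy group is still $\mathrm{SL}_2$, since the map is non-constant and $\mathrm{SL}_2$ is connected. At a root $\zeta\in\overline{\F}_p$ of $g$, the function $u=\sqrt{mn}/g(x)$ has a simple pole. The wild inertia group at $\zeta$ therefore acts through the two characters
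\[ \mathcal A_\psi\Bigl(\pm\frac{2\sqrt{mn}}{g'(\zeta)(x-\zeta)}\Bigr), \]
both of slope $1$. The characters $\mathcal A_\psi(a/(x-\zeta))$ of the wild inertia group are distinct for distinct $a\in\overline{\F}_p$, and $p$ is odd. So the geometric isomorphism class of $\mathrm{End}(\mathcal K_g)$ determines the roots $\zeta$ and the numbers $\pm g'(\zeta)$, and hence $g$ up to sign. If $g\neq\pm\tilde g$, it follows that the self-dual sheaves $\mathcal K_g$ and $\mathcal K_{\tilde g}$ are not geometrically isomorphic, even after a twist of rank one.

Let $Z\subset\mathbb P^1$ consist of $\infty$ and the roots of $g_1\cdots g_h$, so that $|Z|\leq2h+1$, and let $U$ be its complement. Choose one representative $g$ of each class $\{\pm g_i\}$. By the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{Ka90}, the geometric monodromy group of $\bigoplus_g\mathcal K_g$ on $U$ is the full product of one copy of $\mathrm{SL}_2$ for each class. The copy belonging to $g_1$ acts on $\bigotimes_i\Sym^j\mathcal K_{g_i}$ by a multiple of the irreducible representation $\Sym^j$, because the class of $g_1$ occurs only once. As $j\geq1$, this tensor product has no geometric quotient of rank one. Consequently the sheaf
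\[ \mathcal G=\mathcal A_\psi(bx)\otimes\bigotimes_{i=1}^h\Sym^j\mathcal K_{g_i} \]
satisfies $H^2_c(U_{\overline{\F}_p},\mathcal G)=0$. The group $H_c^0$ vanishes as well, since $U$ is affine.

The sheaf $\mathcal G$ is pure of weight $0$ and has rank $(j+1)^h$, and its slopes at each point of $Z$ are at most $1$. The Euler--Poincar\'e formula gives
\[ \dim H^1_c(U_{\overline{\F}_p},\mathcal G)=(|Z|-2)(j+1)^h+\sum_{z\in Z}\mathrm{Swan}_z(\mathcal G)\leq4h(j+1)^h. \]
On $U(\F_p)$ the trace function of $\mathcal G$ is $(-1)^{jh}(j+1)^h$ times the summand in Lemma~\ref{products}, and outside $U(\F_p)$ that summand vanishes. By Deligne's theorem \cite[3.3.4]{De}, the Frobenius eigenvalues on $H^1_c$ have modulus at most $p^{1/2}$. The lemma now follows from the Grothendieck--Lefschetz trace formula. \qed

\begin{thebibliography}{FKMS}

\bibitem[BvH]{BvH} A. S. Bandeira, R. van Handel, \emph{Sharp nonasymptotic bounds on the norm of random matrices with independent entries}, Ann. Probab. \textbf{44} (2016), 2479--2506.

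\bibitem[BM]{BM} V. Blomer, D. Mili\'cevi\'c, \emph{Kloosterman sums in residue classes}, J. Eur. Math. Soc. \textbf{17} (2015), 51--69.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[FKM]{FKM} \'E. Fouvry, E. Kowalski, Ph. Michel, \emph{A study in sums of products}, Philos. Trans. Roy. Soc. A \textbf{373} (2015), 20140309.

\bibitem[FKMS]{FKMS} \'E. Fouvry, E. Kowalski, Ph. Michel, W. Sawin, \emph{Lectures on applied $\ell$-adic cohomology}, arXiv:1712.03173.

\bibitem[FM]{FM} \'E. Fouvry, Ph. Michel, \emph{Sur le changement de signe des sommes de Kloosterman}, Ann. of Math. (2) \textbf{165} (2007), 675--715.

\bibitem[HR]{HR} H. A. Helfgott, M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, AMS Colloquium Publications 53, 2004.

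\bibitem[Ka80]{Ka80} N. M. Katz, \emph{Sommes exponentielles}, Ast\'erisque \textbf{79} (1980).

\bibitem[Ka88]{Ka88} N. M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies 116, Princeton, 1988.

\bibitem[Ka90]{Ka90} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton, 1990.

\bibitem[LZ]{LZ} H. Li, M. Zhong, \emph{A weighted first moment of Kloosterman sums over products of three distinct primes}, arXiv:2612.43500.

\bibitem[MX]{MX} K. Matom\"aki, P. Xi, \emph{Sign changes of Kloosterman sums}, arXiv:2612.24239.

\bibitem[OAI]{OAI} OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint, 2026.

\bibitem[Ve]{Ve} R. Vershynin, \emph{High-dimensional probability}, Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
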